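\documentclass[12pt]{article}
\usepackage{geometry}
\usepackage{amsmath,amsthm,amssymb}
\newcommand\dd{\,\mathrm{d}}
\newcommand\R{\mathbb{R}}
\newcommand\C{\mathbb{C}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\title{One Far Field Pattern Does Not Determine a Star-Shaped Obstacle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We study the inverse problem of determining a sound-soft obstacle in $\R^n$, $n\ge2$, from the far field pattern of one plane wave at one frequency. Recent counterexamples to uniqueness have either several components or a cavity behind a narrow channel. We show that uniqueness fails even for strictly star-shaped obstacles, in every dimension. At every sufficiently high frequency there are two such obstacles with the same far field pattern which differ from the unit ball only in an arbitrarily small neighborhood of one point. Each is smooth apart from a single edge. The edges cannot be removed: obstacles with connected $C^2$ boundaries that share an exposed boundary patch and have the same pattern are equal. The construction carves into the ball a parabolic mirror which synthesizes a prescribed field at its focus.
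\end{abstract}

\section{Introduction}

This paper deals with the amount of scattering data needed to identify an impenetrable target. We begin with the scattering problem. Let $D\subset\R^n$, $n\ge2$, be a bounded Lipschitz domain with connected exterior, let $k>0$, and let $d$ be a unit vector. The total field $u=e^{ikx\cdot d}+u^s$ satisfies
\begin{equation}\label{scat}
\Delta u+k^2u=0\ \text{ in }\R^n\setminus\overline D,\qquad u=0\ \text{ on }\partial D,\qquad
\lim_{r\to\infty}r^{\frac{n-1}2}\Big(\frac{\partial u^s}{\partial r}-iku^s\Big)=0,
\end{equation}
where $r=|x|$. This problem is uniquely solvable, and $u^s=r^{-\frac{n-1}2}e^{ikr}(u_\infty(x/r)+O(1/r))$ defines the far field pattern $u_\infty$ (see \cite{CK}).

Uniqueness theorems at a fixed frequency usually require infinitely many incident directions. This is so in Schiffer's theorem for \eqref{scat} \cite{CK}. It is also so in the theorem of Cakoni, Lee, Monk and Zhang \cite{CLMZ} on the coefficients of a thin screen, which was our starting point and which leaves aside how many directions are really needed. Whether one direction determines a sound-soft obstacle is known as Schiffer's problem. The answer is yes for small obstacles \cite{CS}, for obstacles close to a given one \cite{SU}, for polyhedra \cite{AR} and for nowhere analytic boundaries \cite{HNS}.

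Three recent papers show that in general the answer is no. Wu and Yang \cite{WY} ($n=2,3$) and Yin \cite{Yin} ($n=2$) construct obstacles with several analytic components. Diao, Liu and Tao \cite[Theorem 1.4]{DLT} obtain, for all $n\ge2$, Lipschitz obstacles homeomorphic to a ball. Theirs contain a cavity joined to the exterior by a narrow channel. These examples leave open the class of \emph{star-shaped} obstacles, which admits neither separate reflectors nor hidden cavities. This is the class in which reconstruction methods based on one incident wave are commonly posed, the unknown being a radial function \cite[Chapter 5]{CK}.

We prove that uniqueness fails in this class in every dimension. Our obstacles are balls with a small dimple. The wall of the dimple is a slightly corrugated paraboloid, and its floor is flat and passes through the focus. On the floor sits a nearly hemispherical bump, which can be replaced by a larger one without changing the scattered field.

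The overall scheme is that of \cite{WY,Yin}: solve a local problem for two nodal surfaces, produce the required local field with a reflector, and close the argument by a fixed point. The use of exponentially weighted Fourier spaces, and of Green's identity to recover one scalar equation, also appears in both papers. A spherical shell with two resonant modes and a finite dimensional correction through the reflector, including the role of the doubled degree in Lemma \ref{linear}, appear in \cite{WY}. Two ingredients are different here. First, we solve the local problem for fields that vanish on a plane, in all dimensions, by reducing it to a Toeplitz operator. Second, the reflector is a focusing mirror which forms part of the star-shaped obstacle itself. Focusing makes the local field as large as the nontrapping resolvent estimate allows, so that this estimate suffices to control all edge diffraction and multiple reflection.

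In the next section we state the main result and prove a complementary uniqueness theorem. Section 3 solves the local problem and Section 4 analyzes the mirror. The obstacles are constructed in Section 5.

\section{Formulation of the Inverse Problem}

The data is $u_\infty$ on the whole unit sphere $\mathbb S^{n-1}$, for one $k$ and one $d$, and the unknown is $D$. We write $B_r(x)$ for a ball and $B_r=B_r(0)$. We call $D$ \emph{strictly star-shaped} about $x_*$ if
\[
D=\{x_*+r\omega:\ \omega\in\mathbb S^{n-1},\ 0\le r<f(\omega)\}
\]
with $f$ positive and Lipschitz. For a Lipschitz domain with outward normal $\nu$ this holds if $(x-x_*)\cdot\nu\ge c>0$ almost everywhere on $\partial D$.

\begin{theorem}\label{main}
Let $n\ge2$, $d\in\mathbb S^{n-1}$ and $\varepsilon>0$. There is $k_0$ such that for every $k\ge k_0$ there exist domains $D_1\subsetneq D_2$ with the following properties.
\begin{enumerate}
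\item[(i)] $D_1$ and $D_2$ have the same far field pattern for the incident wave $e^{ikx\cdot d}$.
\item[(ii)] Both are strictly star-shaped about the origin and coincide with the unit ball outside $B_\varepsilon(-d)$.
\item[(iii)] Each boundary is $C^\infty$ except along one $(n-2)$-dimensional sphere, where two real analytic faces meet at a right angle.
\item[(iv)] $D_2\setminus D_1$ lies in a ball of radius $C/k$, where $C$ depends only on $n$.
\end{enumerate}
\end{theorem}

\noindent
By dilation, there is a strictly star-shaped pair satisfying (i) for every $k>0$. Local uniqueness holds when the obstacles can differ only in a set of volume less than $|B_1|k^{-n}$ \cite{SU}. By (iv), this order cannot be improved for star-shaped obstacles.

\begin{remark}
The total field of $D_1$ is smooth across $\partial D_2\setminus\overline{D_1}$ and vanishes there. Hence a sound-soft screen $\Gamma$ placed anywhere on this surface is invisible. So is a screen with the jump conditions $[u]=0$ and $[\partial_\nu u]=(-\nabla_\Gamma\cdot\mu\nabla_\Gamma+k^2\beta)u$, whatever $\mu$ and $\beta$ are. This is the limiting case $\alpha=0$ of the model in \cite{CLMZ}.
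\end{remark}

\subsection{Unique determination of smooth obstacles with a common patch}

We first show that the edges in (iii) cannot be rounded off. Let $G$ be the unbounded component of $\R^n\setminus(\overline{D_1}\cup\overline{D_2})$. If the far field patterns agree, then by Rellich's lemma the total fields $u_1,u_2$ agree in $G$.

We use the boundary doubling inequality. If $\partial D$ is $C^2$ and $u$ solves \eqref{scat}, there is $C=C(u)$ such that
\begin{equation}\label{doubling}
\int_{B_{2s}(y)\setminus D}|u|^2\dd x\le C\int_{B_s(y)\setminus D}|u|^2\dd x\qquad\text{for all }y\in\partial D\text{ and all small }s.
\end{equation}
This is the inequality of \cite{AE,KN} for harmonic functions in Dini domains, applied to $e^{kx_{n+1}}\Re u$ and $e^{kx_{n+1}}\Im u$.

\begin{theorem}\label{rigid}
Let $D_1,D_2$ have connected $C^2$ boundaries and the same far field pattern for one plane wave. If they coincide in a neighborhood of one point of $\partial G$, then $D_1=D_2$.
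\end{theorem}

\begin{proof}
The set $S$ of points of $\partial G$ near which $D_1$ and $D_2$ coincide is open in both boundaries. It suffices to show that it is closed. Let $p\in\overline S$. The outward normals agree at $p$, so in suitable local coordinates $D_j=\{x_n<\phi_j(x')\}$ with $\nabla\phi_j(p')=0$. Near $p$ the set $\{x_n>\max(\phi_1,\phi_2)\}$ lies in $G$.

Suppose that, say, $\phi_2-\phi_1$ takes positive values arbitrarily close to $p'$. Then $u_1$ vanishes on the top and the bottom of $W=\{\phi_1<x_n<\phi_2\}$. Given an integer $J\ge2$, choose $y'$ with $T:=2(\phi_2-\phi_1)(y')>0$, so close to $p'$ that $kT\le1$, that $JT$ is small, and that $|\nabla\phi_j|\le1/(4J)$ for $|x'-y'|\le JT$. Over this ball $W$ has thickness at most $T$.

Let $\mathfrak m(s)$ be the integral of $|u_1|^2$ over $W\cap\{|x'-y'|<s\}$. Let $\chi(x')$ decrease linearly from $1$ to $0$ as $|x'-y'|$ goes from $s$ to $s+T\le JT$. The equation and Poincar\'e's inequality in $x_n$ give
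\[
\frac{\pi^2}{T^2}\int_W|\chi u_1|^2\le\int_W|\nabla(\chi u_1)|^2=\int_W(k^2\chi^2+|\nabla\chi|^2)|u_1|^2 .
\]
Thus $\mathfrak m(s+T)\ge8\,\mathfrak m(s)$, and $\mathfrak m(JT)\ge8^{J-1}\mathfrak m(T)$.

On the other hand, put $y=(y',\phi_1(y'))$. Then $B_{T/4}(y)\setminus\overline{D_1}\subset W$ and $W\cap\{|x'-y'|<JT\}\subset B_{3JT}(y)$. So \eqref{doubling} gives $\mathfrak m(JT)\le CJ^C\mathfrak m(T)$, with $C$ independent of $J$. Since $\mathfrak m(T)>0$, this is impossible for large $J$. Hence $\phi_1=\phi_2$ near $p'$, and $p\in S$.
\end{proof}

\section{A Local Field with Two Nodal Surfaces}\label{local}

From now on $k=1$ and $d=-e_n$. We write $x=(x',x_n)$ and let $\theta$ be the angle between $x$ and $e_n$. A function or set is \emph{zonal} if it depends only on $r$ and $\theta$, and \emph{odd} means odd in $x_n$. Put $\lambda=(n-2)/2$ and, for $m=0,1,\dots$,
\[
j_m(r)=r^{-\lambda}J_{2m+1+\lambda}(r),\qquad h_m(r)=r^{-\lambda}H^{(1)}_{2m+1+\lambda}(r).
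\]
The odd zonal solutions of the Helmholtz equation are series in $j_mP_m$ and $h_mP_m$, where $P_m(\theta)$ is the zonal spherical harmonic of degree $\ell=2m+1$. We take $P_m=2\cos\ell\theta$ if $n=2$. If $n\ge3$ we take the normalized Gegenbauer polynomial \cite[\S18.5]{DLMF}
\[
P_m=\sum_{j=0}^{\ell}\frac{\alpha_j\alpha_{\ell-j}}{\alpha_\ell}e^{i(\ell-2j)\theta},\qquad
\alpha_j=\frac{\Gamma(\lambda+j)}{\Gamma(\lambda)\,j!}\asymp(1+j)^{\lambda-1}.
\]
We can write
\[
P_m=2\cos\theta\;Q_m(e^{2i\theta}),\qquad Q_m(z)=\sum_{j=0}^{2m}q_{mj}z^{m-j}.
\]
The $q_{mj}$ are the alternating partial sums of the coefficients of $P_m$. Therefore $q_{m0}=1$ and
\begin{equation}\label{qmj}
|q_{mj}|\le C(1+j)^n,\qquad \lim_{m\to\infty}q_{mj}=q_j,\qquad q(z):=\sum_{j\ge0}q_jz^j=\frac{(1-z)^{-\lambda}}{1+z}.
\end{equation}
The $Q_m$ are polynomials of degree $m$ in $z+1/z$, orthogonal for the measure $\cos^2\theta\dd S$, and $Q_0=1$.

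\begin{lemma}\label{shell}
There are $0<r_0<r_1$ and $M\ge1$ with the following property. A nontrivial combination of $j_m$ and $h_m$ vanishing at both $r_0$ and $r_1$ exists if and only if $m\in\{0,M\}$. These combinations $\varphi_0,\varphi_M$ can be taken real, and $\varphi_M'/\varphi_0'$ has opposite signs at $r_0$ and $r_1$.
\end{lemma}

\begin{proof}
Let $\Lambda_{m,l}(t)>0$ be the $l$-th Dirichlet eigenvalue of $-\partial_r^2+((2m+1+\lambda)^2-\frac14)r^{-2}$ on $(1,t)$. It is continuous in $t$ and strictly increasing in $m$. Choose $M$ with $\Lambda_{M,1}(2)>\Lambda_{0,2}(2)$. Since $\Lambda_{M,1}/\Lambda_{0,2}\to1/4$ as $t\to1$, we have $\Lambda_{M,1}(t)=\Lambda_{0,2}(t)=:\Lambda$ for some $t$.

If $0<m<M$ then $\Lambda_{m,1}<\Lambda<\Lambda_{m,2}$, and if $m>M$ then $\Lambda_{m,1}>\Lambda$. So we can take $r_0=\sqrt\Lambda$ and $r_1=t\sqrt\Lambda$. The signs are as stated because $\varphi_0$ has one interior zero and $\varphi_M$ has none.
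\end{proof}

We regard radial functions also as functions of $s=2\log(r/r_0)$, so that the two spheres are $s=0$ and $s=a>0$. For $b\in\{0,a\}$ let $c_b=\varphi_M'(b)/\varphi_0'(b)$. Since $c_0c_a<0$, the Laurent polynomial below has a nonzero leading coefficient. We can therefore fix $\sigma\in[1,2]$ such that
\begin{equation}\label{det}
c_aQ_M(e^a\zeta)-c_0Q_M(\zeta)\ne0\qquad\text{for }|\zeta|=e^\sigma .
\end{equation}

Let $\rho=r_0e^{a+2}$, and let $\mathcal I\subset L^2(B_\rho)$ be the closed subspace of odd zonal solutions $I=\sum\beta_m(I)j_mP_m$. Let $\mathcal C$ be the space of complex sequences with $\|\gamma\|=\sum e^{\sigma m}|\gamma_m|<\infty$, and put
\[
V_\gamma=\sum_m\gamma_m\frac{h_m(r)}{h_m(r_0)}P_m .
\]
We use the large order asymptotics of Bessel functions \cite[\S10.19]{DLMF}. Up to constants depending on $m$, they say that $j_m=r^{2m+1}(1+O(1/m))$ uniformly on bounded sets, and $h_m=r^{-2m-n+1}(1+O(1/m))$ uniformly on compact subsets of $\Re r>0$. In particular
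\begin{equation}\label{hank}
e^{ms}\,h_m(r)/h_m(r_0)\longrightarrow e^{-(n-1)s/2}
\end{equation}
uniformly on $\mathcal O=\{s\in\C:\operatorname{dist}(s,[0,a])<1/2\}$. Thus $V_\gamma$ is a radiating solution in $r>r_0e^{-1/4}$, and
\begin{equation}\label{Vdecay}
|V_\gamma|+|\nabla V_\gamma|\le C\|\gamma\|\,r^{-(n-1)/2}\qquad\text{for }r\ge r_0 .
\end{equation}

Let $\mathcal Y$ be the space of sequences $Y=(Y_m)$ of holomorphic functions on $\mathcal O$, real on the real axis, with
\[
\|Y\|=\sum_me^{\sigma m}\sup_{\mathcal O}|e^{ms}Y_m(s)|<\infty .
\]
For $U=I+V_\gamma$ write $U=U^1+iU^2$, with $U^l=\sum Y^l_m(s)P_m$ real. The real linear maps $(I,\gamma)\mapsto Y^l$ are bounded from $\mathcal I\times\mathcal C$ to $\mathcal Y$. For $\gamma$ this follows from \eqref{hank}. For $I$ it follows from the choice of $\rho$ and the bound $|\beta_m(I)j_m(r)|\le C(1+m)^C|r/\rho|^{2m}\|I\|$ on $\mathcal O$. Our reference field is
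\[
I_0+V_{\gamma^0}=\varphi_0P_0+i\varphi_MP_M ,
\]
which vanishes on both spheres.

\subsection{The equations for the nodal surfaces}

For $b\in\{0,a\}$ let $\mathcal A_b$ be the Banach algebra of real Laurent series $F=\sum F_jz^j$ with the norm
\[
\|F\|=\sum_{j\ge0}|F_j|e^{j(b+\sigma)}+\sum_{j<0}|F_j|e^{|j|/4}.
\]
We describe a surface near $s=b$ by $s=b+\eta(z)$, $e^{2i\theta}=ze^{\eta(z)}$. In this parametrization the highest term of each outgoing mode does not feel the displacement $\eta$, so no analyticity is lost.

\begin{lemma}\label{trace}
The formula $\mathcal T_b(Y,\eta)=\sum_mY_m(b+\eta)\,Q_m(ze^\eta)$ defines an analytic map from $\mathcal Y\times\{\eta\in\mathcal A_b:\|\eta\|<1/4\}$ to $\mathcal A_b$, linear in $Y$.
\end{lemma}

\begin{proof}
With $\widetilde Y_m=e^{ms}Y_m$, the $m$-th term equals
\[
\widetilde Y_m(b+\eta)\sum_{j=0}^{2m}q_{mj}\,e^{-mb}z^{m-j}e^{-j\eta}.
\]
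Cauchy's estimates give $\|\widetilde Y_m(b+\eta)\|\le2\sup_{\mathcal O}|\widetilde Y_m|$, and $\|e^{-j\eta}\|\le e^{j/4}$. Moreover
\[
e^{-mb}\|z^{m-j}\|\le e^{\sigma m}e^{-3j/8}.
\]
Indeed, the left side equals $e^{\sigma m}e^{-j(b+\sigma)}$ if $j\le m$, and it is at most $e^{m/4}$ if $m<j\le2m$. By \eqref{qmj} the series is dominated by $C\|Y\|$. The same bounds hold in the complexified spaces, which gives analyticity.
\end{proof}

At the reference field $\mathcal T_b(Y^1,\eta)=\varphi_0(b+\eta)$, and $\varphi_0'(b)\ne0$. By the implicit function theorem, the equation $\mathcal T_b(Y^1,\eta)=0$ has a small solution $\eta_b$ depending analytically on $(I,\gamma)$ near $(I_0,\gamma^0)$. Define
\[
F^b=\mathcal T_b(Y^2,\eta_b),\qquad \mathcal F(I,\gamma)=\big((F^0_j)_{j\ge0},\ (F^a_j)_{j\ge1}\big).
\]
Then $\mathcal F$ is a real analytic map into the product of the $\ell^1$ spaces with weights $e^{j\sigma}$ and $e^{j(a+\sigma)}$, and $\mathcal F(I_0,\gamma^0)=0$.

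\begin{lemma}\label{nodal}
If $(I,\gamma)$ is close enough to $(I_0,\gamma^0)$ and $\mathcal F(I,\gamma)=0$, then $I+V_\gamma$ vanishes on the boundaries of two convex zonal domains $K_1,K_2$. These are symmetric in $x_n$, have real analytic boundaries, and satisfy
\[
B_{r_0e^{-1/8}}\subset K_1\Subset K_2\Subset B_\rho .
\]
\end{lemma}

\begin{proof}
Put $\widetilde U^l=U^l/(2\cos\theta)=\sum Y_m^l(s)Q_m(e^{2i\theta})$. This is an analytic function of $s$ and $\cos2\theta$, and $\widetilde U^1$ is $C^2$-close to $\varphi_0(s)$. So near $s=b$ the function $\widetilde U^1$ vanishes on an analytic surface $s=b+g_b(\theta)$, where $g_b$ is a function of $\cos2\theta$ that is small in $C^2$. These two surfaces bound domains $K_1,K_2$ with the stated geometric properties, and $U^1$ vanishes on both. It remains to show that $U^2$ does too.

For fixed $z$ with $e^{-1/4}\le|z|\le e^{b+\sigma}$, the scalar function $t\mapsto\sum Y^1_m(b+t)Q_m(ze^t)$ is close to $\varphi_0(b+t)$ on $|t|<1/4$, uniformly in $z$. By Rouch\'e's theorem it has exactly one zero in a fixed small disk about $0$, and this zero is $\eta_b(z)$. If $z=e^{2i\theta-g_b(\theta)}$, then $g_b(\theta)$ is also a zero in this disk. Hence on the Jordan curve $z=e^{2i\theta-g_b(\theta)}$, $0\le\theta<\pi$, which encloses the disk $|z|\le e^{-1/4}$, we have
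\[
\eta_b(z)=g_b(\theta),\qquad F^b(z)=\widetilde U^2(b+g_b(\theta),\theta)\in\R .
\]
Since $F^b$ contains no positive powers, it is holomorphic outside this curve, including at infinity. By the maximum principle for $\Im F^b$, it equals the constant $F^b_0$.

Thus $U^2=0$ on $\partial K_1$ and $U^2=2F^a_0\cos\theta$ on $\partial K_2$. Green's identity in $K_2\setminus\overline{K_1}$ now gives
\[
0=\int_{\partial K_2}U^2\,\partial_\nu U^1\dd S=4F^a_0\int_{\partial K_2}\cos^2\theta\;\partial_\nu\widetilde U^1\dd S .
\]
The function $\partial_\nu\widetilde U^1$ has a strict sign on $\partial K_2$, so $F^a_0=0$.
\end{proof}

\subsection{Solution of the equations}

\begin{lemma}\label{linear}
At $(I_0,\gamma^0)$ the partial derivative $\partial_\gamma\mathcal F$ is Fredholm, and the full derivative of $\mathcal F$ is onto.
\end{lemma}

\begin{proof}
Denote variations by a dot and put $v_b^l=\sum_m\dot Y^l_m(b)Q_m(z)$. Then $\dot\eta_b=-v_b^1/\varphi_0'(b)$. Since $\varphi_M(b)=0$, we obtain
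\begin{equation}\label{lin}
\dot F^b=v_b^2-c_b\,Q_M(z)\,v_b^1 .
\end{equation}

First let only $\gamma$ vary. Identify $\dot\gamma$ with the pair of power series $\sum\Re\dot\gamma_m\,\zeta^m$ and $\sum\Im\dot\gamma_m\,\zeta^m$, and substitute $z=e^b\zeta$ in \eqref{lin}. All norms become that of the algebra of absolutely convergent Fourier series on $|\zeta|=e^\sigma$. By \eqref{qmj} and dominated convergence,
\[
\zeta^{-m}e^{-mb}Q_m(e^b\zeta)\longrightarrow q(e^{-b}/\zeta)
\]
in this algebra. An operator on a weighted $\ell^1$ space is compact if it sends the normalized basis vectors to a null sequence. Hence, by \eqref{hank} and apart from the one omitted coefficient $F^a_0$, the operator $\partial_\gamma\mathcal F$ is a compact perturbation of the $2\times2$ block Toeplitz operator whose symbol has the rows
\[
e^{-(n-1)b/2}\,q(e^{-b}/\zeta)\,\big(-c_bQ_M(e^b\zeta),\ 1\big),\qquad b=0,a .
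\]
The function $q$ has no zeros in the unit disk, so by \eqref{det} the determinant of the symbol does not vanish on $|\zeta|=e^\sigma$. A block Toeplitz operator with an absolutely convergent symbol whose determinant does not vanish is Fredholm on $\ell^1$ \cite{GK}. This proves the first claim.

It follows that the range of the full derivative is closed, and we only need to show that it is dense. Varying finitely many coefficients of both $I$ and $\gamma$, we can make finitely many $\dot Y_m^l$ arbitrary real solutions of the radial equations. By Lemma \ref{shell}, the two values $\dot Y^l_m(0)$, $\dot Y_m^l(a)$ are then arbitrary if $m\notin\{0,M\}$. If $m\in\{0,M\}$, the first value is arbitrary and determines the second.

Let $f_0,f_a$ be polynomials in $z+1/z$. For real $t,t'$ put
\[
v_0^1=0,\qquad v_a^1=tQ_{2M},\qquad v_0^2=f_0,\qquad v_a^2=f_a+t'+tc_aQ_MQ_{2M}.
\]
Then \eqref{lin} gives $\dot F^0=f_0$ and $\dot F^a=f_a+t'$, and the constant $t'$ does not appear in $\mathcal F$. This choice is admissible provided the $Q_M$- and $Q_0$-coefficients of $v_a^2$ take the values dictated by $v_0^2$. Since $Q_M^2$ has degree exactly $2M$, it is not orthogonal to $Q_{2M}$. So $Q_MQ_{2M}$ has a nonzero $Q_M$-coefficient. We can therefore meet the first condition by choosing $t$, and then the second by choosing $t'$. Thus the range contains all finitely supported sequences.
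\end{proof}

\begin{theorem}\label{localthm}
There exist a finite dimensional real subspace $E\subset\mathcal I$, a number $\delta>0$, and continuous maps $Z\mapsto e(Z)\in E$ and $Z\mapsto\gamma(Z)\in\mathcal C$ on $\{Z\in\mathcal I:\|Z\|\le\delta\}$ with the following properties. We have $\|e(Z)\|\le1$ and $\|\gamma(Z)-\gamma^0\|\le1$, and the field
\[
I_0+e(Z)+Z+V_{\gamma(Z)}
\]
vanishes on the boundaries of two domains $K_1\Subset K_2$ as in Lemma \ref{nodal}.
\end{theorem}

\begin{proof}
By Lemma \ref{linear} there is a finite dimensional $E$ such that the derivative of $\mathcal F$, restricted to $E\times\mathcal C$, is onto and has a finite dimensional kernel. Apply the implicit function theorem to $\mathcal F(I_0+e+Z,\gamma)=0$, with $(e,\gamma-\gamma^0)$ in a closed complement of that kernel. Then use Lemma \ref{nodal}.
\end{proof}

\section{The Analysis of the Focusing Mirror}\label{mirror}

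We need the classical resolvent estimate for star-shaped obstacles \cite{ML,CWM}. We recall its proof, since we use it in all dimensions and uniformly in the obstacle.

\begin{lemma}\label{resolvent}
Let $L\ge1$ and let $D\subset B_L(x_*)$ be smooth and strictly star-shaped about $x_*$. Let $v$ be the radiating solution of $\Delta v+v=f$ outside $D$ with $v=0$ on $\partial D$, where $f\in L^2$ is supported in $B_L(x_*)$. Then
\[
\|v\|_{H^1(B_L(x_*)\setminus\overline D)}\le C_nL\,\|f\|_{L^2}.
\]
\end{lemma}

\begin{proof}
Take $x_*=0$, $\phi=\max(r,L)$ and $\mathcal Mv=x\cdot\nabla v-i\phi v+\frac{n-1}2v$. Then
\begin{align*}
2\Re(\overline{\mathcal Mv}\,f)={}&\operatorname{div}\big[2\Re(\overline{\mathcal Mv}\,\nabla v)+(|v|^2-|\nabla v|^2)x\big]\\
&-|\nabla v-iv\nabla\phi|^2-(1-|\nabla\phi|^2)|v|^2 .
\end{align*}
Integrate over the exterior of $D$. The flux through large spheres tends to zero, because $\mathcal Mv=O(r^{-(n+1)/2})$ and $|v|^2-|\nabla v|^2=O(r^{-n-1})$. The boundary $\partial D$ contributes $-\int x\cdot\nu\,|\partial_\nu v|^2\dd S\le0$. Hence $\|v\|^2_{H^1(B_L\setminus\overline D)}\le2\|\mathcal Mv\|_{L^2(B_L\setminus\overline D)}\|f\|_{L^2}$, which gives the claim.
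\end{proof}

Fix $0<\tau<1/4$ and a bounded subset $\Psi$ of $C^\infty([0,\pi/2];\R)$. For $\psi\in\Psi$ and large $R$, put $x_*=-(1-\tau)Re_n$ and consider the dimpled ball
\begin{equation}\label{dimple}
B_R(x_*)\setminus\{x:\ x_n\ge0,\ r-x_n\le\tau R+\psi(\theta)\}.
\end{equation}
Its boundary has three faces: part of the sphere, a flat \emph{floor} in $x_n=0$ of radius $\tau R+O(1)$, and a \emph{mirror}
\[
r=r_\psi(\theta):=\frac{\tau R+\psi(\theta)}{1-\cos\theta},\qquad \theta_0+O(1/R)<\theta<\frac\pi2 .
\]
Here $\theta_0$ is the polar angle of the intersection of the sphere with the paraboloid $r-x_n=\tau R$. It is independent of $R$, and $\cos\theta_0\le1/2$ because $x_n\le\tau R$ on the sphere.

On the mirror the outward normal has the direction of $e_n-x/r+O(1/R)$, and
\[
(x-x_*)\cdot(e_n-x/r)=(1-\tau)R(1-\cos\theta)-\tau R+O(1)\ge R/8+O(1).
\]
On the other two faces $(x-x_*)\cdot\nu\ge(1-\tau)R$. So \eqref{dimple} is strictly star-shaped about $x_*$. We mollify its radial function near the two edges, changing the boundary only within distance one of them. The result is a smooth zonal domain $D=D(R,\psi)\subset B_{2R}$, strictly star-shaped about $x_*$. Let $\Omega$ be its exterior.

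Fix smooth cutoffs $\varkappa_0,\varkappa_1$ on $\R$. The first equals $1$ on $(-\infty,\tau/4]$ and $0$ on $[\tau/2,\infty)$. The second equals $1$ on $(-\infty,4]$ and $0$ on $[5,\infty)$. For $t\in\C$ and $\gamma\in\mathcal C$ we define, on $\Omega\cap\{r>r_0e^{-1/4}\}$,
\begin{equation}\label{udef}
u=t\big(1-\varkappa_1(r/R)\big)e^{-ix_n}+\varkappa_0(r/R)V_\gamma+v .
\end{equation}
Here $v$ is the radiating solution in $\Omega$ of $\Delta v+v=f$ with $v=0$ on $\partial D$. The source $f$ is zero for $r<\tau R/4$, and elsewhere it is $-(\Delta+1)$ applied to the first two terms.

Then $u$ solves the Helmholtz equation and vanishes on $\partial D$, and $u-te^{-ix_n}$ is radiating. The function $v$ is zonal and vanishes on the floor, so it extends to an odd solution $I=I(R,\psi,t,\gamma)$ in $B_{\tau R/4}$. In the upper half of this ball
\begin{equation}\label{near}
u=I+V_\gamma .
\end{equation}

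Let $\Sigma=\{\omega\in\mathbb S^{n-1}:\theta_0<\theta<\pi/2\}$ and $A(\theta)=(1-\cos\theta)^{-(n-1)/2}$. For zonal $g$ put
\[
H[g](x)=\int_\Sigma g(\omega)\sin(x\cdot\omega)\dd S(\omega).
\]
By the Funk--Hecke formula, $H[g]\in\mathcal I$ and
\begin{equation}\label{FH}
\beta_m(H[g])=(2\pi)^{n/2}(-1)^m\|P_m\|_{L^2(\mathbb S^{n-1})}^{-2}\int_\Sigma gP_m\dd S .
\end{equation}

\begin{theorem}\label{focus}
There are numbers $C_R\in\C$ with $|C_R|=c\,R^{(n-1)/2}$, where $c>0$ depends only on $n$ and $\tau$, and numbers $\delta_R$ tending to $0$ as $R\to\infty$, with the following property. For all $\psi\in\Psi$, $t\in\C$ and $\gamma\in\mathcal C$,
\[
\sup_{B_{2\rho}}|I|\le C\mathcal N,\qquad \big\|I-tC_RH[Ae^{i\psi}]\big\|_{\mathcal I}\le\delta_R\,\mathcal N,
\]
where $\mathcal N=|t|R^{(n-1)/2}+\|\gamma\|$. The numbers $C_R$ do not depend on $\Psi$.
\end{theorem}

\begin{proof}
\emph{Step 1: a priori bounds.} By \eqref{Vdecay} we have $\|f\|_{L^2}\le CR^{-1/2}\mathcal N$. Lemma \ref{resolvent} with $L=7R$ gives
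\begin{equation}\label{apriori}
\|v\|_{H^1(\Omega\cap B_{6R})}+\|u\|_{H^1(\Omega\cap\{\tau R/4<r<6R\})}\le CR^{1/2}\mathcal N .
\end{equation}
Let $\mathcal J$ be the radial entire solution with $\mathcal J(0)=1$, and let $T=\tau R/8$. For $x\in B_{2\rho}$, the mean value property gives
\[
I(x)\int_{B_T}\mathcal J^2\dd y=\int_{B_T}I(x+y)\mathcal J(y)\dd y .
\]
Since $\int_{B_T}\mathcal J^2\asymp R$, the first assertion follows from \eqref{apriori}.

Consequently the functions $\mathcal N^{-1}(I-tC_RH[Ae^{i\psi}])$ lie in a fixed compact subset of $\mathcal I$. It is therefore enough to show that each of their coefficients $\beta_m$ tends to zero, uniformly in $\psi$, $t$ and $\gamma$. We fix $m$ and test $u$ against an approximate solution that leaves the origin as the multipole $h=h_mP_m$.

\medskip\noindent
\emph{Step 2: the test function.} Choose smooth cutoffs $\chi_0(\theta),\chi_1(\theta)$ with values in $[0,1]$. The first is supported in $[0,\theta_0)$ and equals $1$ near $0$. The second is supported in $(\theta_0,\pi/2)$. The $L^2$ norm $\epsilon$ of $1-\chi_0-\chi_1$ on the upper half sphere can be made as small as we please.

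For large $R$, the rays from the origin in the directions of $\operatorname{supp}\chi_0$ lie in $\Omega$. Those in the directions of $\operatorname{supp}\chi_1$ first meet $\partial D$ on the mirror, away from the rounded edges. On this part of the mirror $|x'|=(\tau R+\psi)\cot(\theta/2)$ is strictly monotone in $\theta$. So it is a graph over $x'$, and the vertical half lines above it lie in $\Omega$.

Let $\Xi(x')$ be the value of $e^{-ix_n}h\chi_1$ at the point of this graph over $x'$, and zero if there is no such point. On the mirror $r-x_n=\tau R+\psi$. The large argument expansion of the Hankel function therefore shows that $R^{(n-1)/2}\Xi(R\,\cdot)$ is bounded in $C^\infty$, and that
\begin{equation}\label{Xi}
\Xi=c'(-1)^me^{i\tau R}e^{i\psi}\,r_\psi^{-(n-1)/2}\big(\chi_1P_m+O(1/R)\big),
\end{equation}
with $c'\ne0$ depending only on $n$. On $\Omega\cap\{x_n>0\}$ put
\[
w=h\Big[\varkappa_0(r/R)+\big(1-\varkappa_0(r/R)\big)\big(\chi_0\,\varkappa_1(r/R)+\chi_1\mathbf 1_{\{r<r_\psi\}}\big)\Big]-e^{ix_n}\,\Xi(x')\,\varkappa_1(x_n/R),
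\]
and let $w=0$ in the rest of $\Omega$. The last term is the reflected beam. The function $w$ is smooth in $\overline\Omega\setminus\{0\}$, is supported in $B_{6R}$, vanishes on $\partial D$, and equals $h$ for $r<\tau R/4$.

For $r\asymp R$ we have $\nabla h=ih\,x/r+O(R^{-(n+1)/2})$. Hence $(\Delta+1)w=f_{\rm top}+f_{\rm err}$, where
\begin{align*}
f_{\rm top}&=\frac{2i}R\Big(h\chi_0\,\varkappa_1'(r/R)-e^{ix_n}\,\Xi\,\varkappa_1'(x_n/R)\Big),\\
f_{\rm err}&=\frac{2i}R\,h\,\varkappa_0'(r/R)\,(1-\chi_0-\chi_1)+O\big(R^{-(n+3)/2}\big).
\end{align*}
Both terms are supported in $\tau R/4\le r\le6R$. Thus
\[
\|f_{\rm err}\|_{L^2}\le C\epsilon R^{-1/2}+O(R^{-3/2}),
\]
where $C$ does not depend on $\chi_0$ and $\chi_1$.

\medskip\noindent
\emph{Step 3: Green's identity.} Apply Green's identity to $u$ and $w$ in $\Omega\cap\{r>\rho\}$. Only the half sphere $r=\rho$ contributes a boundary term. There \eqref{near} holds, and $V_\gamma$ contributes nothing. Since $r^{n-1}(j_mh_m'-j_m'h_m)=2i/\pi$, we obtain
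\begin{equation}\label{green}
-\frac i\pi\,\|P_m\|^2_{L^2(\mathbb S^{n-1})}\,\beta_m(I)=\int uf_{\rm err}\dd x+\int(u-te^{-ix_n})f_{\rm top}\dd x+t\int e^{-ix_n}f_{\rm top}\dd x .
\end{equation}
By \eqref{apriori}, the first integral is at most $(C\epsilon+o(1))\mathcal N$ in modulus.

For the second integral, cut off the radiating solution $u-te^{-ix_n}$ between $r=2R$ and $r=3R$. This represents it, for $r>3R$, as a volume potential $\int\Phi(x,y)g(y)\dd y$. Here $\Phi$ is the outgoing fundamental solution, $g$ is supported in $|y|\le3R$, and $\|g\|_{L^2}\le C\mathcal N$. The two parts of $\int\Phi(x,y)f_{\rm top}(x)\dd x$ have the phases $|x|+|x-y|$ and $x_n+|x-y|$. They are supported in $|x|\ge4R$ and $x_n\ge4R$ respectively, where the $x$-gradients of these phases have length at least one. The amplitudes are smooth on the scale $R$. By repeated integration by parts, the second integral in \eqref{green} is $O(R^{-N})\mathcal N$ for every $N$.

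Consider the third integral. After the substitution $x=Ry$, the first part of $f_{\rm top}$ contributes $R^{(n-1)/2}$ times an integral with a fixed leading amplitude and the phase $R|y|(1-\cos\theta)$. By the Riemann--Lebesgue lemma along each ray, this contribution is $o(R^{(n-1)/2})$. The second part of $f_{\rm top}$ contributes exactly $2i\int\Xi\dd x'$. Up to $O(1/R)$, the map from directions to $x'/R$ is a stereographic projection, so $\mathrm dx'=r_\psi^{\,n-1}(1+O(1/R))\dd S$. By \eqref{Xi},
\[
\int\Xi\dd x'=c'(-1)^me^{i\tau R}(\tau R)^{(n-1)/2}\Big(\int_\Sigma Ae^{i\psi}\chi_1P_m\dd S+O(1/R)\Big).
\]
Replacing $\chi_1$ by $1$ changes the last integral by at most $C\epsilon$. Comparing \eqref{green} with \eqref{FH}, we find
\[
\big|\beta_m(I)-tC_R\,\beta_m(H[Ae^{i\psi}])\big|\le(C\epsilon+o(1))\,\mathcal N,
\qquad C_R=-(2\pi)^{1-n/2}c'e^{i\tau R}(\tau R)^{(n-1)/2}.
\]
All error terms are uniform in $\psi\in\Psi$. Letting $R\to\infty$ and then $\epsilon\to0$ completes the proof.
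\end{proof}

\section{Construction of the Two Obstacles}\label{construction}

The corrugation $\psi$ changes only the phase of the wave that arrives at the focus. We show that this is enough to produce any local field approximately, up to a constant factor. Let $I_0$, $E$ and $\delta$ be as in Theorem \ref{localthm}, and let $\mathcal E$ be the closed unit ball of $E$.

\begin{lemma}\label{phase}
There are $\kappa>0$ and a continuous map $\xi\mapsto\psi_\xi$ from $\mathcal E$ to $C^\infty([0,\pi/2];\R)$ such that
\[
\big\|\kappa^{-1}H[Ae^{i\psi_\xi}]-I_0-\xi\big\|_{\mathcal I}\le\delta/2\qquad\text{for all }\xi\in\mathcal E .
\]
Moreover, $\psi_\xi$ is independent of $\xi$ near $\theta_0$ and near $\pi/2$.
\end{lemma}

\begin{proof}
The functions $H[g]$ with zonal $g\in C_c^\infty(\Sigma)$ are dense in $\mathcal I$. Indeed, suppose that $I\in\mathcal I$ is orthogonal to all of them. Then the zonal analytic function $\omega\mapsto\int_{B_\rho}\overline{I(x)}\sin(x\cdot\omega)\dd x$ vanishes on $\Sigma$, hence on the whole sphere. By the Funk--Hecke formula every $\beta_m(I)$ is zero.

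Approximating $I_0$ and a basis of $E$, we obtain zonal $g_\xi\in C_c^\infty(\Sigma)$, affine in $\xi$, with $\|H[g_\xi]-I_0-\xi\|\le\delta/4$ on $\mathcal E$. Choose $\kappa>0$ so small that $p_\xi:=\kappa g_\xi/A$ satisfies $|p_\xi|\le1/2$. For a large integer $N$ put
\[
\psi_\xi(\theta)=N\theta+2\arg\big(1+p_\xi(\theta)e^{-iN\theta}\big).
\]
Then
\[
e^{i\psi_\xi}=\frac{e^{iN\theta}+p_\xi}{1+\overline{p_\xi}\,e^{iN\theta}}=p_\xi+(1-|p_\xi|^2)\sum_{j\ge1}(-\overline{p_\xi})^{j-1}e^{ijN\theta}.
\]
One integration by parts in $\theta$ gives $H[Ae^{i\psi_\xi}]=\kappa H[g_\xi]+O(1/N)$, uniformly on $B_\rho$ and in $\xi$. It remains to fix $N$ large enough.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Choose $\tau<\min(1/4,\varepsilon/3)$ and apply Theorem \ref{focus} with $\Psi=\{\psi_\xi:\xi\in\mathcal E\}$. The $\psi_\xi$ agree near the edges of \eqref{dimple}, so we can use the same rounding for all $\xi$. Put $t=(\kappa C_R)^{-1}$. For $\xi\in\mathcal E$ and $\|Z\|\le\delta$ let
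\[
I(\xi,Z)=I\big(R,\psi_\xi,t,\gamma(Z)\big).
\]
Here $\mathcal N$ is bounded independently of $R$, $\xi$ and $Z$. By Theorem \ref{focus} and Lemma \ref{phase} there is $R_0$ such that
\[
\|I(\xi,Z)-I_0-\xi\|_{\mathcal I}\le\delta\qquad\text{whenever }R\ge R_0 .
\]

Fix any $R\ge R_0$. The map
\[
(\xi,Z)\longmapsto\big(e(Z),\ I(\xi,Z)-I_0-\xi\big)
\]
sends the closed convex set $\mathcal E\times\{\|Z\|\le\delta\}$ into itself. It is continuous, since the solution of the exterior Dirichlet problem depends continuously on the source and on smooth deformations of the boundary. Its image is relatively compact, since the solutions $I(\xi,Z)$ are uniformly bounded on $B_{2\rho}$. By Schauder's theorem it has a fixed point, at which
\[
I(\xi,Z)=I_0+e(Z)+Z .
\]

Let $D=D(R,\psi_\xi)$ and let $u$ be the corresponding field \eqref{udef}. By \eqref{near} and Theorem \ref{localthm}, $u$ vanishes on the upper halves of $\partial K_1$ and $\partial K_2$. The open lower halves of $K_1$ and $K_2$ lie in $D$. Put
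\[
D_1=D\cup K_1,\qquad D_2=D\cup K_2 .
\]
Then $D_1\subsetneq D_2$. For $j=1,2$ the function $u/t$ solves the Helmholtz equation outside $D_j$, vanishes on $\partial D_j$, and differs from $e^{-ix_n}$ by a radiating solution. It is therefore the total field of both obstacles, and their far field patterns coincide.

Each $K_j$ is convex, contains the origin and is symmetric in $x_n$. Hence $x\cdot\nu>0$ and $\nu_n\ge0$ on the upper half of $\partial K_j$, and there
\[
(x-x_*)\cdot\nu=x\cdot\nu+(1-\tau)R\,\nu_n\ge c>0 .
\]
Thus $D_j$ is strictly star-shaped about $x_*$. Its boundary is smooth except on $\partial K_j\cap\{x_n=0\}$, where by symmetry $\partial K_j$ meets the floor at a right angle. We also have $D_2\setminus D_1\subset B_\rho$, and $\rho$ depends only on $n$. Finally, the dimple lies within distance $2\tau R+O(1)$ of the point $x_*+Re_n$.

Translate $x_*$ to the origin, dilate by $1/R$, and rotate $-e_n$ to $d$. After increasing $R_0$ if necessary, this gives (i)--(iv) with $k=R$ and $k_0=R_0$.
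\end{proof}

\section{Conclusion}

We have shown that one far field pattern does not determine a strictly star-shaped sound-soft obstacle in any dimension, even when the obstacle is known to be a ball outside an arbitrarily small set. Under that a priori information the dividing line is the regularity of the boundary. Uniqueness holds for connected $C^2$ boundaries and fails as soon as one edge is allowed.

We have not settled Schiffer's problem for general obstacles with connected $C^2$ boundary, or for convex obstacles. By Theorem \ref{rigid}, a counterexample with connected $C^2$ boundaries cannot come from a local modification such as ours.

\begin{thebibliography}{99}
\bibitem{AE} V. Adolfsson and L. Escauriaza, $C^{1,\alpha}$ domains and unique continuation at the boundary, \emph{Comm. Pure Appl. Math.} 50 (1997), 935--969.
\bibitem{AR} G. Alessandrini and L. Rondi, Determining a sound-soft polyhedral scatterer by a single far-field measurement, \emph{Proc. Amer. Math. Soc.} 133 (2005), 1685--1691.
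\bibitem{CLMZ} F. Cakoni, H. Lee, P. Monk and Y. Zhang, A spectral target signature for thin surfaces with higher order jump conditions, arXiv:2201.06178.
\bibitem{CWM} S. N. Chandler-Wilde and P. Monk, Wave-number-explicit bounds in time-harmonic scattering, \emph{SIAM J. Math. Anal.} 39 (2008), 1428--1455.
\bibitem{CK} D. Colton and R. Kress, \emph{Inverse Acoustic and Electromagnetic Scattering Theory}, 3rd edition, Springer, 2013.
\bibitem{CS} D. Colton and B. D. Sleeman, Uniqueness theorems for the inverse problem of acoustic scattering, \emph{IMA J. Appl. Math.} 31 (1983), 253--259.
\bibitem{DLT} H. Diao, H. Liu and L. Tao, Geometric rigidity and flexibility in inverse obstacle scattering from a single far-field pattern, arXiv:2612.39303.
\bibitem{GK} I. C. Gohberg and M. G. Krein, Systems of integral equations on a half line with kernels depending on the difference of arguments, \emph{Amer. Math. Soc. Transl. (2)} 14 (1960), 217--287.
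\bibitem{HNS} N. Honda, G. Nakamura and M. Sini, Analytic extension and reconstruction of obstacles from few measurements for elliptic second order operators, \emph{Math. Ann.} 355 (2013), 401--427.
\bibitem{KN} I. Kukavica and K. Nystr\"om, Unique continuation on the boundary for Dini domains, \emph{Proc. Amer. Math. Soc.} 126 (1998), 441--446.
\bibitem{ML} C. S. Morawetz and D. Ludwig, An inequality for the reduced wave operator and the justification of geometrical optics, \emph{Comm. Pure Appl. Math.} 21 (1968), 187--203.
\bibitem{DLMF} F. W. J. Olver et al. (eds.), \emph{NIST Handbook of Mathematical Functions}, Cambridge University Press, 2010.
\bibitem{SU} P. Stefanov and G. Uhlmann, Local uniqueness for the fixed energy fixed angle inverse problem in obstacle scattering, \emph{Proc. Amer. Math. Soc.} 132 (2004), 1351--1354.
\bibitem{WY} C. Wu and J. Yang, Nonuniqueness in inverse scattering from a single plane wave: I. Schiffer's problem, arXiv:2612.38266.
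\bibitem{Yin} P. Yin, Nonuniqueness in planar inverse obstacle scattering for a single incident plane wave, arXiv:2612.35174.
\end{thebibliography}

\end{document}
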